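\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Blow-up for NLS with derivative]{Finite time blow-up and strong instability of degenerate solitons for nonlinear Schr\"odinger equations with derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$-critical equation
\[iu_t=-u_{xx}-i|u|^2u_x-b|u|^4u,\quad (t,x)\in\R\times\R,\ b>0.\]
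Fukaya and Hayashi proved that its degenerate solitons are orbitally unstable. We prove that for every $b>0$ they are unstable by finite time blow-up. More precisely, we determine all the values of mass, energy and momentum which are taken by blow-up solutions. In particular the mass of the degenerate soliton is the sharp threshold for global existence, and blow-up occurs at the threshold. Our minimal mass solutions blow up at the rate $|t|^{-2/3}$ for positive momentum and $|t|^{-1}$ for zero momentum, and these rates are the slowest possible, including the constants. We also show that for an open set of data near the soliton the scaling parameter follows a radial Kepler equation, and that the algebraic solitons are unstable for every $b>0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the equation
\begin{equation}\label{eq}
iu_t=-u_{xx}-i|u|^2u_x-b|u|^4u,\quad (t,x)\in\R\times\R .
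\end{equation}
We write $(v,w)=\operatorname{Re}\int v\overline w\,dx$, and use the same symbol for duality pairings. The flow conserves
\begin{align*}
\tag{Energy} E(u)&=\frac12\|u_x\|_{L^2}^2-\frac14(i|u|^2u_x,u)-\frac b6\|u\|_{L^6}^6,\\
\tag{Mass} M(u)&=\|u\|_{L^2}^2,\\
\tag{Momentum} P(u)&=(iu_x,u),
\end{align*}
and \eqref{eq} reads $iu_t=E'(u)$. The scaling $u\mapsto\lam^{1/2}u(\lam^2t,\lam x)$ maps solutions to solutions and multiplies $M$, $P$, $E$ by $1$, $\lam$, $\lam^2$, respectively.

We use the following local theory (see Ozawa \cite{Oz96}). Each $u_0\in H^1(\R)$ generates a unique maximal solution in $C(I;H^1)\cap L^4_{\rm loc}(I;W^{1,\infty})$. The local existence time, and the norm of the local solution in this class, are controlled by $\|u_0\|_{H^1}$. Hence $\|u_x(t)\|_{L^2}\to\infty$ at a finite endpoint of $I$, and we then say that $u$ \emph{blows up}. By the usual energy estimates, $H^j$-regularity persists for every $j\in\mathbb N$.

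Let $b\ge0$ and $\gamma=1+\frac{16}3b$. For $-2\sqrt\omega<c\le2\sqrt\omega$ there is a soliton $u_{\omega,c}=e^{i\omega t}\phi_{\omega,c}(x-ct)$. By scaling it is enough to consider $\omega=1$, where
\begin{gather*}
\phi_{1,c}(x)=\Phi_c(x)\exp\Bigl(\frac{ic}2x-\frac i4\int_0^x\Phi_c^2\Bigr),\\
\Phi_c(x)^2=\frac{2(4-c^2)}{\sqrt{c^2+\gamma(4-c^2)}\cosh(\sqrt{4-c^2}\,x)-c}\quad(|c|<2),\qquad
\Phi_2(x)^2=\frac8{4x^2+\gamma}.
\end{gather*}
The solitons with $c=2\sqrt\omega$ are called \emph{algebraic}. The profile $\phi_{1,c}$ is a critical point of the action $S_c=E+\frac12M+\frac c2P$. For $b>0$ there is exactly one $\kappa_0\in(0,1)$ with $E(\phi_{1,2\kappa_0})=P(\phi_{1,2\kappa_0})=0$ (see \cite{O14,H21}), and the solitons with $c=2\kappa_0\sqrt\omega$ are called \emph{degenerate}. We set
\[M^*=M(\phi_{1,2\kappa_0}).\]

\begin{definition}
The soliton $u_{\omega,c}$ is \emph{stable} if, for each $\alpha>0$, all solutions starting close enough to $\phi_{\omega,c}$ in $H^1$ are global and stay within $H^1$-distance $\alpha$ of $\{e^{i\theta}\phi_{\omega,c}(\cdot-y):\theta,y\in\R\}$. It is \emph{unstable} if it is not stable. It is \emph{strongly unstable} if every $H^1$-neighborhood of $\phi_{\omega,c}$ contains the initial datum of a solution which blows up in finite time.
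\end{definition}

Let us recall what is known. For $b=0$ the equation is gauge equivalent to the integrable derivative NLS. In this case all $H^1$-solutions are global (Bahouri and Perelman \cite{BP22}) and all solitons are stable. The latter is due to Colin and Ohta \cite{CO06} for $c<2\sqrt\omega$, and to a recent preprint of Shen, Wu and Yang \cite{SWY26} for $c=2\sqrt\omega$. The solitons which exist for $b<0$ are also stable \cite{H20}.

For $b>0$, Ohta \cite{O14} proved stability for $c<2\kappa_0\sqrt\omega$ and instability for $2\kappa_0\sqrt\omega<c<2\sqrt\omega$. For small $b>0$, instability was obtained in \cite{NOW17} for algebraic solitons and in \cite{N20} for degenerate solitons. The work closest to ours is that of Fukaya and Hayashi \cite[Theorem 1.3]{FH21}. For every $b>0$ and $\phi=\phi_{1,2\kappa_0}$, they showed that the solution with datum $\phi+\eps_0$ leaves a fixed small neighborhood of the orbit of $\phi$ if
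\begin{equation}\label{FH}
0<\|\eps_0\|_{H^1}^2\le\beta|(\eps_0,\phi)|,\qquad \eps_0\perp\{\chi,i\phi,\phi',i\phi'\}.
\end{equation}
Here $\beta$ is small and $\chi$ is the negative eigenfunction of the linearized operator.

These results do not tell whether singularities form. Extending a theorem of Wu \cite{Wu15} for $b=0$, Hayashi \cite{H21} proved that solutions are global and bounded if $M<M^*$, or if $M=M^*$ and $P<0$, and he conjectured that this mass condition is sharp. Kim \cite{K23} proved that solutions with $E,P\le0$ and mass slightly above $M^*$ stay close to $\phi$ up to phase, translation and scaling, and recorded the existence of blow-up solutions for $b>0$ as an open question. The classical arguments are not available. There is no pseudo-conformal symmetry, and the derivative of the variance contains the term $\int x|u|^4$, which has a sign only on a half-line (cf.\ \cite{Wu13}). To our knowledge no blow-up solution of \eqref{eq} on $\R$ was known.

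Our main result is the following.

\begin{theorem}\label{thm:main}
Let $b>0$ and $(M_0,E_0,P_0)\in\R^3$. The equation \eqref{eq} has an $H^1$-solution with mass $M_0$, energy $E_0$ and momentum $P_0$ which blows up in finite time if and only if one of the following holds:
\begin{enumerate}[\rm(a)]
\item $M_0>M^*$;
\item $M_0=M^*$ and $P_0>0$;
\item $M_0=M^*$, $P_0=0$ and $E_0>0$.
\end{enumerate}
\end{theorem}

The necessity follows from \cite[Theorems 1.4 and 1.7]{H21}, and we include a short proof. The new part is the existence, which proves Hayashi's conjecture for all $b>0$.

To describe the solutions we need some notation. From now on $b>0$ and, unless stated otherwise,
\[c=2\kappa_0,\quad\phi=\phi_{1,c},\quad S=S_c,\quad L=S''(\phi),\quad \Lambda v=\tfrac12v+yv_y .\]
By Lemma \ref{lem:L} below, $L\psi=i\Lambda\phi$ has a unique solution $\psi\perp\ker L$, and
\[k:=(L\psi,\psi)>0 .\]
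This constant depends only on $b$. For $\tau>0$ we put
\[
\ell(\tau)=\begin{cases}
\bigl(\frac{9cP_0}{4k}\bigr)^{1/3}\tau^{2/3}&\text{if }P_0>0,\\[3pt]
\bigl(\frac{2E_0}{k}\bigr)^{1/2}\tau&\text{if }P_0=0<E_0 .
\end{cases}
\]

\begin{theorem}\label{thm:blow}
Let $E_0,P_0\in\R$ satisfy $P_0>0$ or $P_0=0<E_0$.
\begin{enumerate}[\rm(i)]
\item Let $z^*\in C_c^\infty(\R\setminus\{0\})$, with $z^*=0$ if $P_0=0$. There exist $t_0<0$, a solution $u\in C([t_0,0);H^1)$ of \eqref{eq} with
\[(M,E,P)(u)=(M^*,E_0,P_0)+(M,E,P)(z^*),\]
and functions $\lam(t)$, $\theta(t)$, $\xi(t)$ such that, as $t\uparrow0$,
\[\lam^{1/2}e^{-i\theta}\bigl(u(t)-z^*\bigr)(\lam\cdot+\xi)\to\phi\ \text{ in }H^1,\qquad \frac{\lam(t)}{\ell(|t|)}\to1 .\]
In particular $\ell(|t|)\|u_x(t)\|_{L^2}\to\|\phi'\|_{L^2}$. Moreover $\xi(t)\to0$ if $P_0>0$, while $\xi(t)/\log(1/|t|)\to c\sqrt{k/(2E_0)}$ if $P_0=0$.
\item Every solution with $(M,E,P)(u)=(M^*,E_0,P_0)$ which blows up at a finite time $T$ satisfies
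\[\liminf_{t\to T}\ell(|T-t|)\|u_x(t)\|_{L^2}\ge\|\phi'\|_{L^2}.\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every $b>0$ the degenerate solitons are strongly unstable. The blow-up data close to the soliton can be chosen with $M=M^*$. They can also be chosen with $M>M^*$, $E<0$ and $P=0$.
\end{corollary}

The next theorem removes the orthogonality conditions from \eqref{FH}, and describes the solution while its scale changes by an arbitrarily large factor.

\begin{theorem}\label{thm:kepler}
For any $N>1$ and $\alpha>0$ there is $\beta>0$ with the following property. Let $u_0=\phi+\eps_0\in H^1(\R)$, $\mu_1=(\eps_0,\phi)$, $\mu_2=(\eps_0,i\phi')$ and $\delta=(|\mu_1|+|\mu_2|)^{1/2}$. Assume that $0<\|\eps_0\|_{H^1}^2\le\beta\delta^2$. Let $\nu(t)$ solve
\begin{equation}\label{kepler}
k\nu''=-\frac{c\mu_2}{\nu^2}-\frac{2\mu_1}{\nu^3},\qquad\nu(0)=1,\quad\nu'(0)=0,
\end{equation}
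and let $T\in(0,N/\delta]$ be such that $1/N\le\nu\le N$ on $[0,T]$. Then the solution $u$ with $u(0)=u_0$ exists on $[-T,T]$, and
\[\inf_{\theta,\xi\in\R}\bigl\|\nu(t)^{1/2}e^{-i\theta}u(t,\nu(t)\cdot+\xi)-\phi\bigr\|_{H^1}<\alpha\quad\text{for }|t|\le T.\]
\end{theorem}

\begin{remark}
The data \eqref{FH} have $\mu_2=0$, so that $\nu(t)^2=1-2\mu_1t^2/k$. Thus Theorem \ref{thm:kepler} contains \cite[Theorem 1.3]{FH21}. It shows in addition that, for $\beta$ small enough, $\|u_x\|_{L^2}$ exceeds any prescribed level if $\mu_1>0$, and falls below any prescribed positive level if $\mu_1<0$.
\end{remark}

\begin{remark}
We do not prove that all the data \eqref{FH} with $\mu_1>0$ blow up, nor that the minimal mass solutions of Theorem \ref{thm:blow} are unique up to symmetries.
\end{remark}

Finally, we remove the smallness assumption of \cite{NOW17}.

\begin{theorem}\label{thm:alg}
For every $b>0$ the algebraic solitons $u_{\omega,2\sqrt\omega}$ are unstable.
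\end{theorem}

With the results recalled above, this decides the stability of every soliton of \eqref{eq}: it is unstable if and only if $b>0$ and $c\ge2\kappa_0\sqrt\omega$.

Let us explain the mechanism of blow-up. Suppose that $u$ is, up to symmetries, a function $v\approx\phi$ at scale $\lam$. The conservation laws give
\begin{equation}\label{h}
S(v)-S(\phi)=h(\lam):=\lam^2E_0+\frac c2\lam P_0+\frac12(M_0-M^*).
\end{equation}
To first order a contracting soliton has the shape $v=\phi-\lam\lam_t\psi$, so that formally
\[\frac k2\lam_t^2-\frac{cP_0}{2\lam}+\frac{M^*-M_0}{2\lam^2}=E_0 .\]
This is the energy relation of a radial Kepler problem, and (a)--(c) are exactly the cases in which $\lam$ can reach zero.

We construct a profile $V(\lam)$ which has the prescribed conserved quantities to arbitrarily high order. We then solve backward from times close to the singularity and use compactness. This scheme goes back to Merle \cite{M90}. For minimal mass blow-up without pseudo-conformal symmetry it was developed by Rapha\"el and Szeftel \cite{RS11}, and by Le Coz, Martel and Rapha\"el \cite{LMR16}, who used high order profiles and found non-conformal rates for the double power NLS. The addition of a regular part which is flat at the singularity is an idea of Bourgain and Wang \cite{BW97}.

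In contrast to \cite{RS11,LMR16}, we use no energy--Morawetz estimate for the remainder $\eps$, and so the derivative in the nonlinearity causes no loss. The three conservation laws bound $\|\eps\|_{H^1}^2$ by one linear functional of $\eps$, which refines the quantity $(\eps,i\Lambda\phi)$ of \cite{FH21}. It then suffices to integrate a scalar differential inequality.

Section \ref{sec:2} collects properties of the soliton. The profile is constructed in Section \ref{sec:3}, and the modulation equations are derived in Section \ref{sec:4}. In Section \ref{sec:5} we prove Theorem \ref{thm:blow}~(i), Theorem \ref{thm:main} and Corollary \ref{cor}. Theorem \ref{thm:blow}~(ii) and Theorem \ref{thm:kepler} are proved in Section \ref{sec:6}, and Theorem \ref{thm:alg} in Section \ref{sec:7}.

\section{Linear and variational structure}\label{sec:2}

\subsection{The linearized operator}
Let $\cS$ be the Schwartz class. The operator $\Lambda$ is skew-symmetric, $i\Lambda$ is symmetric, and $\del_y\Lambda=(\Lambda+1)\del_y$. For $v\in\cS$ the symmetries of $E$ and $P$ give
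\begin{equation}\label{sym}
\begin{gathered}
(E'(v),iv)=(E'(v),v_y)=0,\qquad E''(v)\Lambda v=(\Lambda+2)E'(v),\\
(E'(v),\Lambda v)=2E(v),\qquad (iv_y,\Lambda v)=\tfrac12P(v).
\end{gathered}
\end{equation}
Since $E'(\phi)+\phi+ci\phi'=0$ and $P(\phi)=0$, we obtain
\begin{equation}\label{LL}
L\Lambda\phi=-2\phi-ci\phi',\qquad(\phi,\Lambda\phi)=(i\phi',\Lambda\phi)=(i\phi',\phi)=0 .
\end{equation}

The reflection $\cR v(y)=\overline{v(-y)}$ preserves $E$, $M$ and $P$, and $\cR u(-t)$ solves \eqref{eq} whenever $u(t)$ does. We call a function $v$ of $y$ \emph{even} if $\cR v=v$ and \emph{odd} if $\cR v=-v$. Even functions are orthogonal to odd ones. The soliton $\phi$ is even. The operators $L$ and $\Lambda$ preserve parity, while $\del_y$ and multiplication by $i$ reverse it. We rely on the following spectral result.

\begin{proposition}[{\cite[Proposition 1.2]{FH21}}]\label{prop:spec}
The kernel of $L$ is spanned by $i\phi$ and $\phi'$. The operator $L$ has exactly one negative eigenvalue, which is simple. If $\chi$ is its eigenfunction, then $(Lv,v)\gtrsim\|v\|_{H^1}^2$ for all $v\in H^1$ orthogonal to $\chi$, $i\phi$ and $\phi'$.
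\end{proposition}

Let $L^{-1}$ denote the inverse of $L$ on $(\ker L)^\perp$. The kernel consists of odd functions, so $L^{-1}$ is defined on all even functions.

\begin{lemma}\label{lem:L}
\begin{enumerate}[\rm(i)]
\item $L^{-1}$ maps $\cS\cap(\ker L)^\perp$ into $\cS$ and preserves parity.
\item $\psi=L^{-1}(i\Lambda\phi)$ is well defined and odd, and $k=(i\Lambda\phi,\psi)>0$.
\item $\del_c\phi:=\del_c\phi_{1,c}|_{c=2\kappa_0}\in\cS$ is even, $L\del_c\phi=-i\phi'$, and $(\phi,\del_c\phi)>0$.
\item There is $C>0$ such that, if $\eps\in H^1$ satisfies
\begin{equation}\label{orth}
(\eps,i\phi)=(\eps,\phi')=(\eps,i\psi)=0,
\end{equation}
then
\begin{equation}\label{coer}
(L\eps,\eps)\ge C^{-1}\|\eps\|_{H^1}^2-C(\eps,2\phi+ci\phi')^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $L=L_0+L_1$, where $L_0=-\del_y^2+ci\del_y+1$ and $L_1$ is a first order operator with coefficients in $\cS$. The symbol of $L_0$ is positive because $c<2$. Hence $L_0^{-1}$ gains two derivatives in every polynomially weighted Sobolev space. Iterating $v=L_0^{-1}(Lv-L_1v)$ shows that $v\in\cS$ if $v\in H^2$ and $Lv\in\cS$. Parity is preserved since $L$ commutes with $\cR$.

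(ii) By \eqref{LL}, the odd function $i\Lambda\phi$ is orthogonal to $\ker L$. The even function $\Lambda\phi$ is also orthogonal to $\ker L$, and $(L\Lambda\phi,\Lambda\phi)=0$. Proposition \ref{prop:spec} therefore forces $(\Lambda\phi,\chi)\ne0$. By simplicity $\cR\chi=\pm\chi$, so $\chi$ is even. Thus $\psi\neq0$ is orthogonal to $\chi$ and to $\ker L$, and $k>0$.

(iii) The equation follows by differentiating $S_c'(\phi_{1,c})=0$. The explicit formula gives
\[M(\phi_{1,c})=\frac4{\sqrt\gamma}\arccos\frac{-c}{\sqrt{c^2+\gamma(4-c^2)}},\]
which has positive derivative for $0<c<2$.

(iv) Write $\eps=\tau\Lambda\phi+v$ with $v\perp\chi$. Then $v\perp\ker L$. The last condition in \eqref{orth} gives $k\tau=(v,i\psi)$, so $|\tau|+\|\eps\|_{H^1}\lesssim\|v\|_{H^1}$. Now \eqref{coer} follows from
\[\|v\|_{H^1}^2\lesssim(Lv,v)=(L\eps,\eps)+2\tau(\eps,2\phi+ci\phi')\]
and Young's inequality.
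\end{proof}

\subsection{A variational inequality}
Characterizations of the solitons on the Nehari manifold can be found in \cite{CO06,H21,K23}. It is convenient here to fix the $L^\infty$-norm instead, and to use the classical Bogomol'nyi argument.

\begin{lemma}\label{lem:var}
Let $0<c\le2$ be arbitrary.
\begin{enumerate}[\rm(i)]
\item If $v\in H^1$ and $\|v\|_{L^\infty}=\Phi_c(0)$, then $S_c(v)\ge S_c(\phi_{1,c})$.
\item If $\|v_n\|_{L^\infty}=\Phi_c(0)$, $M(v_n)=M(\phi_{1,c})$ and $S_c(v_n)\to S_c(\phi_{1,c})$, then $e^{i\theta_n}v_n(\cdot+y_n)\to\phi_{1,c}$ in $H^1$ for some $\theta_n,y_n\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $v\mapsto w=v\exp(-\frac{ic}2y+\frac i4\int_0^y|v|^2)$ is a homeomorphism of $H^1$. Expanding $|w_y|^2$ we find
\begin{equation}\label{gauge}
S_c(v)=\frac12\int\bigl(|w_y|^2+W(|w|)\bigr),\quad W(\rho)=\Bigl(1-\frac{c^2}4\Bigr)\rho^2+\frac c4\rho^4-\frac\gamma{16}\rho^6 .
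\end{equation}
We have $(\Phi_c')^2=W(\Phi_c)$, and $W>0$ on $(0,\Phi_c(0))$. If $\|w\|_{L^\infty}=\Phi_c(0)$, then
\begin{equation}\label{bog}
\frac12\int\bigl(|w_y|^2+W(|w|)\bigr)\ge\int\sqrt{W(|w|)}\,\bigl||w|_y\bigr|\ge2\int_0^{\Phi_c(0)}\sqrt{W(\rho)}\,d\rho,
\end{equation}
with equality for $w=\Phi_c$. This proves (i).

For (ii) we may assume that $v_n(0)=\Phi_c(0)$. By \eqref{gauge} the functions $w_n$ are bounded in $H^1$. Let $w$ be the weak limit of a subsequence. Then $w(0)=\|w\|_{L^\infty}=\Phi_c(0)$. By lower semicontinuity and Fatou's lemma, $w$ gives equality in \eqref{bog} and $\|\del_yw_n\|_{L^2}\to\|w_y\|_{L^2}$. Hence $|w|$ is monotone on each half-line, and $|w_y|=||w|_y|=\sqrt{W(|w|)}$ a.e. It follows that $w$ is positive and is obtained from $\Phi_c$ by inserting an interval of constancy, containing $0$, at the maximum. Since $M(w)\le M(\Phi_c)$, this interval is a point and $w=\Phi_c$. The $H^1$-norms converge, so the convergence is strong.
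\end{proof}

\section{Construction of the blow-up profile}\label{sec:3}

Let $(E_0,P_0)$ be as in Theorem \ref{thm:blow}, and define $h$ by \eqref{h} with $M_0=M^*$. We set
\[
(p,a_1)=\begin{cases}(2,\sqrt{cP_0/k})&\text{if }P_0>0,\\ (1,\sqrt{2E_0/k})&\text{if }P_0=0,\end{cases}
\qquad \lam=r^p .
\]
Then $\lam^2E_0$ and $\lam P_0$ are even polynomials in $r$, and $h=\frac k2a_1^2r^2+O(r^4)$. A dot denotes the operator $\lam\del_\lam=\frac rp\del_r$. For a function $V$ of $(r,y)$ we put
\[DV=\Lambda V-\dot V .\]

\begin{proposition}\label{prop:profile}
For every integer $K\ge1$ there are polynomials
\[V=\phi+\sum_{j=1}^{2K}r^jV_j,\qquad a=\sum_{j=1}^Ka_jr^{2j-1},\qquad\sigma=c+\sum_{j=1}^K\sigma_jr^{2j},\]
where $V_j\in\cS$, $\cR V_j=(-1)^jV_j$, $a_j,\sigma_j\in\R$ and $a_1$ is as above, such that
\begin{equation}\label{F}
F:=E'(V)+V+\sigma iV_y-aiDV=O(r^{2K+1})\quad\text{in }\cS
\end{equation}
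and
\begin{equation}\label{consV}
|M(V)-M^*|+|P(V)-\lam P_0|+|E(V)-\lam^2E_0|=O(r^{2K+2}).
\end{equation}
\end{proposition}

\begin{proof}
For any polynomials of this form, $F=\sum r^jF_j$ is a polynomial with $F_j\in\cS$ and $\cR F_j=(-1)^jF_j$. Also $M(V)$, $P(V)$ and $E(V)$ are even polynomials in $r$. By \eqref{sym},
\begin{gather}
(V,DV)=-\tfrac12\lam\del_\lam M(V),\qquad(iV_y,DV)=\tfrac12(1-\lam\del_\lam)P(V),\label{id1}\\
(F,iV)=-a(V,DV),\qquad(F,V_y)=a(iV_y,DV),\label{id2}\\
(F,DV)=(2-\lam\del_\lam)E(V)+(V,DV)+\sigma(iV_y,DV).\label{id3}
\end{gather}
We argue by induction. For $K=0$ the triple $(V,a,\sigma)=(\phi,0,c)$ satisfies \eqref{F} and \eqref{consV}. Let $K\ge1$, and suppose that $(V,a,\sigma)$ has been constructed for $K-1$.

\emph{Odd order.} By \eqref{id1}, \eqref{id2} and the induction hypothesis, $(F,iV)$ and $(F,V_y)$ are $O(r^{2K+1})$. Since $F=r^{2K-1}F_{2K-1}+O(r^{2K})$, this gives $F_{2K-1}\perp\ker L$. We add $a_Kr^{2K-1}$ to $a$ and $r^{2K-1}V_{2K-1}$ to $V$, where
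\[V_{2K-1}=-L^{-1}F_{2K-1}+a_K\psi .\]
For any $a_K$ the new error satisfies $F=O(r^{2K})$. We choose $a_K$ so that $S(V)$ and $h$ have the same coefficient of $r^{2K}$. If $K=1$, the coefficient in $S(V)$ is $\frac k2a_1^2$, so our $a_1$ has this property. If $K\ge2$, then $S'(V)=a_1r\,i\Lambda\phi+O(r^2)$. The coefficient is therefore an affine function of $a_K$ with slope $a_1k\ne0$, and the choice is possible.

\emph{Even order.} Let $F_{2K}$ be the coefficient of the new error. It is even. We add $\sigma_Kr^{2K}$ to $\sigma$ and $r^{2K}V_{2K}$ to $V$, where
\[V_{2K}=-L^{-1}F_{2K}+\sigma_K\del_c\phi .\]
Then \eqref{F} holds. The coefficient of $r^{2K}$ in $S(V)$ is unchanged, because $S'(\phi)=0$. By Lemma \ref{lem:L}~(iii) we can choose $\sigma_K$ so that the coefficient of $r^{2K}$ in $M(V)$ vanishes.

\emph{Conserved quantities.} The two steps do not change the coefficients of order at most $2K-2$. By evenness, $M(V)=M^*+O(r^{2K+2})$ and
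\[E(V)=\lam^2E_0+e_1r^{2K}+O(r^{2K+2}),\quad P(V)=\lam P_0+e_2r^{2K}+O(r^{2K+2})\]
for some $e_1,e_2\in\R$. The choice of $a_K$, and the coefficient of $r^{2K}$ in \eqref{id3}, give respectively
\[e_1+\frac c2e_2=0,\qquad\Bigl(2-\frac{2K}p\Bigr)e_1+\frac c2\Bigl(1-\frac{2K}p\Bigr)e_2=0 .\]
Hence $e_1=0$, and $e_2=0$ because $c\ne0$. This proves \eqref{consV}.
\end{proof}

\section{Modulation theory}\label{sec:4}

We treat two settings at once.
\begin{enumerate}[\rm(I)]
\item $(V,a,\sigma,F)=(\phi,0,c,0)$, $\lam>0$ is arbitrary, and $z=0$.
\item $(V,a,\sigma,F)$ is given by Proposition \ref{prop:profile}, $r=\lam^{1/p}$ is small, and $z$ is a smooth solution of \eqref{eq}.
\end{enumerate}
In (II), the letter $C_0$ denotes constants which depend only on $b$, $E_0$ and $P_0$, and \emph{not on $K$}. Other constants, and the required smallness of $r$, may depend on $K$ and $z$. For each $K$ we have, as $r\to0$,
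\begin{equation}\label{lim}
V\to\phi,\quad DV\to\Lambda\phi,\quad\lam\del_\lam DV\to0\quad\text{in }\cS,\qquad\frac ar\to a_1,\quad\frac{\dot a}a\to\frac1p,
\end{equation}
as well as $\sigma\to c$ and $\dot\sigma\to0$. These limits do not depend on $K$, which is the reason why the constants $C_0$ below do not.

\subsection{Decomposition of the solution}
We write a solution $u$ as $u=z+w$, where
\begin{equation}\label{dec}
w(t,x)=\frac{e^{i\theta(t)}}{\lam(t)^{1/2}}\,v\Bigl(t,\frac{x-\xi(t)}{\lam(t)}\Bigr),\qquad v=V|_{\lam=\lam(t)}+\eps,
\end{equation}
and $\eps(t)$ is small in $H^1$ and satisfies \eqref{orth}. The Jacobian of the three conditions \eqref{orth} with respect to phase, rescaled translation and $\log\lam$ is close to the matrix of products of $(-i\phi,\phi',\Lambda\phi)$ with $(i\phi,\phi',i\psi)$. By \eqref{LL} and parity this matrix is $\operatorname{diag}(-\|\phi\|_{L^2}^2,\|\phi'\|_{L^2}^2,-k)$.

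The implicit function theorem thus has the usual consequences. Any representation \eqref{dec} with small $\eps$ can be corrected so that \eqref{orth} holds, by changing these three parameters by $O(\|\eps\|_{L^2})$. The resulting parameters are unique, with $\theta$ taken modulo $2\pi$. They continue as $C^1$-functions of $t$ as long as $\eps$, and in (II) also $r$, remains small. For the regularity one lets the symmetries act on the Schwartz functions in \eqref{orth}, and uses $w\in C^1_tH^{-1}$.

We introduce the time $s$ by $ds=\lam^{-2}dt$, and set
\[m=(m_1,m_2,m_3)=\Bigl(\theta_s-1,\ \frac{\xi_s}\lam-\sigma,\ \frac{\lam_s}\lam+a\Bigr).\]
Let $f(v)=-i|v|^2v_y-b|v|^4v$ and $\tilde z=\lam^{1/2}e^{-i\theta}z(t,\lam y+\xi)$. Then
\[iv_s=E'(v)+\theta_sv+\frac{\xi_s}\lam iv_y+\frac{\lam_s}\lam i\Lambda v+G,\qquad G=f(\tilde z+v)-f(\tilde z)-f(v).\]
Therefore, in the sense of tempered distributions,
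\begin{equation}\label{epseq}
i\eps_s=\cL\eps+m_1(V+\eps)+m_2i(V+\eps)_y+m_3i(DV+\Lambda\eps)+R(\eps)+F+G .
\end{equation}
Here $\cL=E''(V)+1+\sigma i\del_y-ai\Lambda$ is symmetric, and $R(\eps)=f(V+\eps)-f(V)-f'(V)\eps$ satisfies $\|R(\eps)\|_{L^2}\le C_0\|\eps\|_{H^1}^2$.

We pair \eqref{epseq} with $Z\in\{\phi,i\phi',\psi\}$. The left-hand side vanishes by \eqref{orth}. We obtain a linear system for $m$ whose matrix is close to $\operatorname{diag}(\|\phi\|_{L^2}^2,\|\phi'\|_{L^2}^2,k)$. Hence
\begin{equation}\label{mod}
|m|\le C_0\|\eps\|_{H^1}+C_0\sum_Z|(F+G,Z)| .
\end{equation}
In setting (I) the same system gives bounded linear forms $l_j$ on $H^1$ such that
\begin{equation}\label{modI}
m_j=l_j(\eps)+O(\|\eps\|_{H^1}^2),\qquad l_3(\eps)=-k^{-1}(\eps,i\Lambda\phi).
\end{equation}

\subsection{A refined virial functional}
In setting (II) we define
\[B=(\eps,iDV).\]

\begin{lemma}\label{lem:B}
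Assume that $\|\eps\|_{H^1}\le r^K$, and that $(G,Z)=O(r^{2K+1})$ uniformly for $Z$ in bounded subsets of $\cS$. Then, for small $r$, we have $|m|\le C_0r^K$ and
\[|B_s|\le C_0\bigl(|(\eps,V)|+|(\eps,iV_y)|+a|B|+r^{2K}\bigr).\]
\end{lemma}

\begin{proof}
The bound on $m$ follows from \eqref{mod} and \eqref{F}. We have
\[B_s=-(i\eps_s,DV)+(m_3-a)(\eps,i\lam\del_\lam DV),\]
and we insert \eqref{epseq}. Note that $(iDV,DV)=0$, while $(V,DV)$ and $(iV_y,DV)$ are $O(r^{2K+2})$ by \eqref{id1} and \eqref{consV}. Using \eqref{lim} for the terms of size $|m|\|\eps\|_{H^1}$ and $\|\eps\|_{H^1}^2$, we get
\[\bigl|B_s+(\eps,\cL DV+ai\lam\del_\lam DV)\bigr|\le C_0r^{2K}+O(r^{2K+1}).\]
By \eqref{sym}, $E''(V)DV=(D+2)E'(V)$. Also $\del_yD=(D+1)\del_y$. Therefore
\begin{align*}
\cL DV+ai\lam\del_\lam DV&=(D+2)E'(V)+DV+\sigma i(D+1)V_y-aiD^2V\\
&=(D+2)F-2V-(\sigma-\dot\sigma)iV_y+(2a-\dot a)iDV .
\end{align*}
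Since $(D+2)F=O(r^{2K+1})$ in $\cS$, the lemma follows.
\end{proof}

\section{Proof of blow-up}\label{sec:5}

\subsection{Uniform estimates}
Let $E_0$, $P_0$ and $z^*$ be as in Theorem \ref{thm:blow}~(i). Let $z$ be the solution with $z(0)=z^*$, restricted to a compact time interval around $0$. Thus $z=0$ if $p=1$. All space-time derivatives of $z$ are bounded. They all vanish at $(t,x)=(0,0)$, because the equation expresses them as polynomials without constant term in $z$, $\bar z$ and their $x$-derivatives. Consequently, if $\zeta$ is $z$ or any of its derivatives, then
\begin{equation}\label{flat0}
|\zeta(t,x)|\le C_j(|t|+|x|)^j\quad\text{for all }j\ge0 .
\end{equation}

We work in setting (II). The integer $K\ge5$ is fixed in Lemma \ref{lem:close}, and then $r_0>0$ is chosen small. Put
\[t_*(r)=-\frac{p\,r^{2p-1}}{(2p-1)a_1},\qquad
\xi_*(r)=\begin{cases}-2cr/a_1&\text{if }p=2,\\-(c/a_1)\log r&\text{if }p=1.\end{cases}\]
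Take $r_n\downarrow0$ with $r_n<r_0$, and let $t_n=t_*(r_n)$. Let $u_n$ be the solution of \eqref{eq} for which $u_n(t_n)-z(t_n)$ is given by \eqref{dec} with
\[r=r_n,\quad\theta=0,\quad\xi=\xi_*(r_n),\quad\eps=0 .\]
Let $I_n=(t_n',t_n]$ be the maximal interval on which $u_n$ exists, has the decomposition \eqref{dec}, \eqref{orth}, and satisfies
\begin{equation}\label{boot}
r<r_0,\qquad\|\eps\|_{H^1}<r^K,\qquad\text{and, if }p=2,\quad|t|+|\xi|<r^{1/2}.
\end{equation}
All estimates in this subsection hold on $I_n$, with constants independent of $n$ and $r_0$.

By \eqref{flat0} and \eqref{boot},
\begin{equation}\label{flat}
|\zeta(t,\lam y+\xi)|\le C_jr^j(1+|y|)^{2j}\quad\text{for all }j\ge0 .
\end{equation}
Every monomial in $G$ contains a factor $\tilde z$ or $\tilde z_y$, up to conjugation. Its other factors are bounded in $L^\infty$, except for at most one factor $v_y$, which is bounded in $L^2$. So the hypotheses of Lemma \ref{lem:B} hold. In particular $|m|\le C_0r^K$, and
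\begin{equation}\label{rs}
r_s=\frac rp(m_3-a)=-\frac{a_1}pr^2(1+O(r)).
\end{equation}
Thus $r$ decreases in time, and
\[\frac{dt}{dr}=-\frac p{a_1}r^{2p-2}(1+O(r)),\qquad\frac{d\xi}{dr}=-\frac{pc}{a_1}r^{p-2}(1+O(r)).\]
Integrating from $r_n$ we obtain
\begin{equation}\label{par}
t=t_*(r)+O(r^{2p}),\qquad\xi=\xi_*(r)+O(r^p).
\end{equation}

For $H=M,P,E$ we write $d=0,1,2$ and $H_0=M^*,P_0,E_0$, respectively. Then $H(v)=\lam^dH(w)$.

\begin{lemma}\label{lem:cons}
For $H=M,P,E$ we have $H(v)-H(V)=O(r^{2K+1})$ on $I_n$.
\end{lemma}

\begin{proof}
By \eqref{consV}, $H(w(t_n))=H_0+O(r_n^{2K+2-pd})$. Since $r_n\le r$, it follows that $\lam^dH(w(t_n))=H(V)+O(r^{2K+2})$. It remains to show that
\begin{equation}\label{almost}
\lam^d\bigl|H(w(t))-H(w(t_n))\bigr|=O(r^{2K+1}).
\end{equation}
The left-hand side is zero if $z=0$. So let $p=2$.

Split $w=w_1+w_2$ according to $v=V+\eps$. Then $\|w_2\|_{L^2}\le r^K$ and $\|w_2\|_{H^1}\le r^{K-2}$. We claim that
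\begin{equation}\label{inter}
\int|\zeta|\,|w|^j(|w|+|w_x|)\,dx=O(r^{2K-2})\quad\text{for }1\le j\le4 .
\end{equation}
Indeed, by \eqref{flat} and the boundedness of $V$ in $\cS$, the terms containing $w_1$ or $\del_xw_1$ are smaller than any power of $r$. The remaining terms are $O(\|w_2\|_{L^2}\|w_2\|_{H^1})$.

Now write
\begin{equation}\label{split}
H(z+w)=H(z)+H(w)+(H'(z),w)+J_H .
\end{equation}
Here $J_M=J_P=0$. The term $J_E$ is a sum of integrals of monomials which have degree between $2$ and $5$ in $w$, degree at least $1$ in $z$, and at most one derivative. Hence $J_E=O(r^{2K-2})$ by \eqref{inter}.

The function $Y=-iH'(z)$ equals $-2iz$, $2z_x$ or $z_t$. In each case it solves the linearized equation $iY_t=E''(z)Y$. Therefore
\[\frac d{dt}(H'(z),w)=-\bigl(Y,f(z+w)-f(z)-f'(z)w\bigr)=O(r^{2K-2}),\]
again by \eqref{inter}. Since $r$ decreases and $|t-t_n|=O(r^3)$, the quantity $(H'(z),w)$ varies by $O(r^{2K+1})$ on $[t,t_n]$. The quantities $H(z+w)$ and $H(z)$ are conserved, and $\lam^2=r^4$. Hence \eqref{split} implies \eqref{almost}.
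\end{proof}

\begin{lemma}\label{lem:close}
If $K$ is large and then $r_0$ is small, we have $\|\eps\|_{H^1}\le\frac12r^K$ on $I_n$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:cons} for $M$ and $P$ gives
\begin{equation}\label{MP}
|(\eps,V)|+|(\eps,iV_y)|\le C_0r^{2K}.
\end{equation}
In particular $(\eps,2\phi+ci\phi')=O(r^{K+1})$. By Lemma \ref{lem:cons} and Taylor's formula,
\[O(r^{2K+1})=S(V+\eps)-S(V)=(S'(V),\eps)+\tfrac12(L\eps,\eps)+O(r^{2K+1}).\]
By \eqref{F} we have $S'(V)=aiDV-(\sigma-c)iV_y+F$. Using \eqref{MP}, we find
\[aB=-\tfrac12(L\eps,\eps)+O(r^{2K+1}).\]
Together with \eqref{coer}, this gives
\begin{equation}\label{epsB}
a|B|\le C_0r^{2K},\qquad\|\eps\|_{H^1}^2\le C_0r|B|+O(r^{2K+1}).
\end{equation}
Lemma \ref{lem:B} now yields $|B_s|\le C_0r^{2K}$, and so $|dB/dr|\le C_0r^{2K-2}$ by \eqref{rs}. Since $B=0$ at $r=r_n$, we obtain $|B|\le C_0r^{2K-1}/(2K-1)$. Returning to \eqref{epsB},
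\[\|\eps\|_{H^1}^2\le\Bigl(\frac{C_0}{2K-1}+O(r)\Bigr)r^{2K}.\]
The constant $C_0$ does not depend on $K$. We fix $K$ with $C_0/(2K-1)\le1/8$, and then take $r_0$ small.
\end{proof}

By \eqref{par} the interval $I_n$ is bounded. On $I_n$ we have $r\ge r_n$, so $u_n$ is bounded in $H^1$, and both $u_n$ and its decomposition extend beyond $t_n'$. By Lemma \ref{lem:close} and \eqref{par}, the last two inequalities in \eqref{boot} are still strict at $t_n'$. Hence $r(t_n')=r_0$. By \eqref{par},
\[t_n'<t_0:=\tfrac12t_*(r_0)<0\quad\text{for all }n .\]

\subsection{Proofs of the blow-up results}

\begin{proof}[Proof of Theorem \ref{thm:blow} {\rm(i)}]
Let $t_0<\bar t<0$. By \eqref{par}, $r$ is bounded from below on $[t_0,\bar t]$, uniformly for large $n$. So $u_n$ is bounded in $L^\infty_tH^1$ on this interval, and $\del_tu_n$ is bounded in $L^\infty_tH^{-1}$. By the local theory $u_n$ is also bounded in $L^4_tW^{1,\infty}$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence satisfies $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\in[t_0,0)$. This convergence is locally uniform in $x$. Hence $u$ solves \eqref{eq}, and it belongs to $L^\infty_tH^1\cap L^4_tW^{1,\infty}$ on each $[t_0,\bar t]$.

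For two solutions $u,\tilde u$ in this class, an integration by parts gives
\[\Bigl|\frac d{dt}\|u-\tilde u\|_{L^2}^2\Bigr|\le C\bigl(1+\|u_x\|_{L^\infty}+\|\tilde u_x\|_{L^\infty}\bigr)\|u-\tilde u\|_{L^2}^2 .\]
So $u$ coincides with the solution given by the local theory for the datum $u(t_0)$, and $u\in C([t_0,0);H^1)$.

For each fixed $t$, the parameters $(r,e^{i\theta},\xi)$ of $u_n(t)$ converge along a further subsequence. Thus $w=u(t)-z(t)$ has the form \eqref{dec}, with $\|\eps\|_{H^1}\le r^K$ and with \eqref{par}. The relation $t=t_*(r)$ is equivalent to $r^p=\ell(|t|)$. Also $V\to\phi$ and $z(t)\to z^*$ in $H^1$ as $t\uparrow0$. This proves all the asymptotic statements.

Finally we let $t\uparrow0$ in \eqref{split}. By \eqref{flat} and \eqref{inter}, the last two terms tend to zero. Moreover $H(w)=\lam^{-d}H(V+\eps)=H_0+O(r^{K-4})$. Hence $H(u)=H(z^*)+H_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
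In cases (b) and (c) we apply Theorem \ref{thm:blow}~(i) with $z^*=0$. In case (a), take a real function $z_0\in C_c^\infty(\R\setminus\{0\})$ of mass $M_0-M^*$, and let $z^*=e^{inx}z_0$. Then $P(z^*)=-n(M_0-M^*)<P_0$ for large $n$. We apply Theorem \ref{thm:blow}~(i) to the pair $(E_0-E(z^*),P_0-P(z^*))$.

Conversely, suppose that $u$ blows up at $T$. We have
\[\tfrac12\|u_x\|_{L^2}^2\le E_0+\tfrac14\|u\|_{L^\infty}^2M_0^{1/2}\|u_x\|_{L^2}+\tfrac b6\|u\|_{L^\infty}^4M_0,\]
so $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. Put
\begin{equation}\label{tilde}
\tilde\lam(t)=\Phi_c(0)^2\|u(t)\|_{L^\infty}^{-2},\qquad\tilde v(t)=\tilde\lam^{1/2}u(t,\tilde\lam\,\cdot).
\end{equation}
By \eqref{h} and Lemma \ref{lem:var}~(i), $h(\tilde\lam)=S(\tilde v)-S(\phi)\ge0$. Since $\tilde\lam\to0$, either one of (a)--(c) holds or $(M_0,E_0,P_0)=(M^*,0,0)$. In the latter case Lemma \ref{lem:var}~(ii), applied to a constant sequence, shows that $u$ is a degenerate soliton up to phase and translation. This solution is global, a contradiction.
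\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling we may assume that $\omega=1$. Let $u$ be given by Theorem \ref{thm:blow}~(i). For fixed $t<0$, the datum $\lam^{1/2}e^{-i\theta}u(t,\lam\cdot+\xi)$ generates a solution which blows up at the time $|t|/\lam(t)^2$. Its $H^1$-distance to $\phi$ tends to $\|z^*\|_{L^2}$ as $t\uparrow0$. For data with $M=M^*$, take $z^*=0$. For the other data, take $z^*$ with small mass and $P(z^*)<0$, and let $P_0=-P(z^*)$ and $E_0<-E(z^*)$.
\end{proof}

\section{Dynamics of the scaling parameter}\label{sec:6}

In this section we work in setting (I). Let $u$ have conserved quantities $(M_0,E_0,P_0)$, and let $h$ be as in \eqref{h}. We define
\[A=k^{-1}(\eps,i\Lambda\phi),\qquad\eta=\eps-A\psi,\qquad\rho=\bigl(|M_0-M^*|+\lam|P_0|+\lam^2|E_0|\bigr)^{1/2}.\]
Since $\psi$ satisfies \eqref{orth}, so does $\eta$.

\begin{lemma}\label{lem:dyn}
There is a bounded linear form $q$ on $H^1$ such that, as long as $\|\eps\|_{H^1}$ and $\rho$ are small,
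\begin{gather}
\|\eps\|_{H^1}\le C\rho,\qquad|(\eta,\phi)|+|(\eta,i\phi')|\le C\rho^2,\label{d1}\\
h(\lam)-\tfrac k2A^2\ge C^{-1}\|\eta\|_{H^1}^2-C\rho^3,\label{d2}\\
\lam\lam_t=-A+O(\rho^2),\label{d3}\\
k\lam^2A_t=-\lam h'(\lam)+A\,q(\eta)+O(\|\eta\|_{H^1}^2+\rho^3).\label{d4}
\end{gather}
The form $q$ and the constants depend only on $b$.
\end{lemma}

\begin{proof}
The conservation laws give
\begin{gather*}
2(\eps,\phi)=M_0-M^*-M(\eps),\qquad2(\eps,i\phi')=\lam P_0-P(\eps),\\
h(\lam)=\tfrac12(L\eps,\eps)+O(\|\eps\|_{H^1}^3).
\end{gather*}
By parity $\psi$ is orthogonal to $\phi$ and $i\phi'$. So \eqref{d1} follows from \eqref{coer}. Since $(L\psi,\eta)=0$, we have $(L\eps,\eps)=kA^2+(L\eta,\eta)$, and \eqref{coer} for $\eta$ gives \eqref{d2}. The relation \eqref{d3} follows from \eqref{modI}, because $m_3=\lam\lam_t$.

To prove \eqref{d4}, we write \eqref{epseq} as $i\eps_s=S'(v)+m_1v+m_2iv_y+m_3i\Lambda v$ and pair it with $-\Lambda\phi$. By \eqref{LL} and the identity $\lam h'(\lam)=2E(v)+\frac c2P(v)$,
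\[kA_s=-\lam h'(\lam)+\Gamma(\eps)-m_1(\eps,\Lambda\phi)-m_2(i\eps_y,\Lambda\phi)-m_3(\eps,i\Lambda^2\phi),\]
where
\[\Gamma(\eps)=2E(\phi+\eps)+\tfrac c2P(\phi+\eps)-(S'(\phi+\eps),\Lambda\phi).\]
This is a continuous polynomial on $H^1$. For $\eps\in\cS$ it equals $(S'(\phi+\eps),\Lambda\eps)$, by \eqref{sym}. Hence $\Gamma$ has no constant or linear part, and its quadratic part $\Gamma_2$ equals $(L\eps,\Lambda\eps)$ on $\cS$. By \eqref{modI} we get $kA_s=-\lam h'(\lam)+Q(\eps)+O(\rho^3)$, with the bounded quadratic form
\[Q(\eps)=\Gamma_2(\eps)-l_1(\eps)(\eps,\Lambda\phi)-l_2(\eps)(i\eps_y,\Lambda\phi)-l_3(\eps)(\eps,i\Lambda^2\phi).\]
At $\eps=\psi$ the two middle terms vanish by parity, and $l_3(\psi)=-1$. Therefore
\[Q(\psi)=(i\Lambda\phi,\Lambda\psi)+(\psi,i\Lambda^2\phi)=0 .\]
Expanding $Q(A\psi+\eta)$, we obtain \eqref{d4}.
\end{proof}

The symmetry $u(t)\mapsto\cR u(-t)$ preserves the conserved quantities and $\mu_1,\mu_2$. In the next two proofs we may thus restrict ourselves to the forward time direction.

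\begin{proof}[Proof of Theorem \ref{thm:blow} {\rm(ii)}]
The function $\tilde v(t)$ in \eqref{tilde} has mass $M^*$, and $S(\tilde v(t))\to S(\phi)$ as $t\uparrow T$. By Lemma \ref{lem:var}~(ii), $u$ has the decomposition (I) near $T$, with $\|\eps\|_{H^1}\to0$ and $\lam\to0$. We have $\rho=O(\lam^{1/p})$ and $h(\lam)=(\frac k2a_1^2+o(1))\lam^{2/p}$. So \eqref{d2} and \eqref{d3} give
\[|\lam\lam_t|\le(a_1+o(1))\lam^{1/p}.\]
Integrating up to $T$, we get $\lam(t)\le(1+o(1))\ell(T-t)$. Since $\lam\|u_x\|_{L^2}\to\|\phi'\|_{L^2}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kepler}]
Fix $N$. It suffices to consider a sequence of data with $\|\eps_0\|_{H^1}=o(\delta)$, and of admissible times $T$, and to prove the conclusion along a subsequence. We omit the index. Since $\delta^2\lesssim\|\eps_0\|_{H^1}$, we have $\delta\to0$. We may assume that $\mu_j/\delta^2\to\bar\mu_j$. Expanding $M$, $P$ and $E$ at $\phi$, we see that the coefficients of $h/\delta^2$ converge to those of
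\[g(\lam)=-(\bar\mu_1+c\bar\mu_2)\lam^2+c\bar\mu_2\lam+\bar\mu_1 .\]
Note that $g(1)=0$ and $\lam(0)\to1$.

As long as $1/(2N)\le\lam\le2N$, we have $\rho=O(\delta)$, and $\|\eps\|_{H^1}=O(\delta)$ by \eqref{d1}. Hence the solution and its decomposition exist on $[0,T']$, where $T'$ is the smaller of $T$ and the first time at which $\lam\in\{1/(2N),2N\}$. We use the slow time $\tau=\delta t$, and assume that $\delta T'\to\tau_*\in[0,N]$. By \eqref{d3} and \eqref{d4}, $\lam$ and $A/\delta$ are bounded and uniformly Lipschitz in $\tau$. We claim that
\begin{equation}\label{conv}
\sup_{[0,T']}|\lam-\nu|\to0 .
\end{equation}

This is clear if $\tau_*=0$, so let $\tau_*>0$. Along a subsequence, $(\lam,A/\delta)\to(\bar\lam,\bar A)$ uniformly on compact subintervals of $[0,\tau_*)$. On these intervals we may also assume that $\eta/\delta\to\bar\eta$ weakly-$*$ in $L^\infty_\tau H^1$, and $m_j/\delta\to\bar m_j$ weakly-$*$ in $L^\infty_\tau$. By \eqref{epseq} and \eqref{d3},
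\[i\delta\lam^2\eps_\tau=L\eta+m_1\phi+m_2i\phi'+O(\delta^2)\]
when tested against a Schwartz function. We divide by $\delta\lam^2$ and use that $\eps_\tau\to0$ in the sense of distributions. This gives
\[L\bar\eta+\bar m_1\phi+\bar m_2i\phi'=0\quad\text{for a.e. }\tau .\]
The function $\bar\eta$ satisfies \eqref{orth}, and it is orthogonal to $\phi$ and $i\phi'$ by \eqref{d1}. Hence $(L\bar\eta,\bar\eta)=0$, and $\bar\eta=0$ by \eqref{coer}.

Let $\mathcal N=g(\bar\lam)-\frac k2\bar A^2$. By \eqref{d2}, $\|\eta/\delta\|_{H^1}^2\le C\mathcal N+o(1)$. In particular $\mathcal N\ge0$. As $g(1)=0$, this gives $\bar A(0)=0$ and $\mathcal N(0)=0$. Since $q(\eta/\delta)$ tends weakly to zero, \eqref{d3} and \eqref{d4} yield
\[\bar\lam\bar\lam'=-\bar A,\qquad\bigl|k\bar\lam^2\bar A'+\bar\lam g'(\bar\lam)\bigr|\le C\mathcal N\quad\text{a.e.}\]
Therefore
\[|\mathcal N'|=\bar\lam^{-2}|\bar A|\,\bigl|k\bar\lam^2\bar A'+\bar\lam g'(\bar\lam)\bigr|\le C\mathcal N,\]
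and $\mathcal N\equiv0$ by Gronwall's lemma. It follows that
\[k\bar\lam''=\frac{g'(\bar\lam)}{\bar\lam^2}-\frac{2g(\bar\lam)}{\bar\lam^3}=-\frac{c\bar\mu_2}{\bar\lam^2}-\frac{2\bar\mu_1}{\bar\lam^3},\qquad\bar\lam(0)=1,\quad\bar\lam'(0)=0 .\]
This is the limit of \eqref{kepler} in the variable $\tau$. Continuous dependence for this ODE and the uniform Lipschitz bounds prove \eqref{conv}.

Since $1/N\le\nu\le N$, \eqref{conv} shows that eventually $T'=T$. Moreover $\lam/\nu\to1$ and $\|\eps\|_{H^1}\to0$ uniformly on $[0,T]$, which gives the conclusion.
\end{proof}

\section{Instability of algebraic solitons}\label{sec:7}

In this section $c=2$, $\phi=\phi_{1,2}$, $\Phi=\Phi_2$ and $S=S_2$. We follow the Lyapunov functional method of \cite{GSS87}, as used in \cite{O14,NOW17}. The new point is a negative direction which is available for every $b>0$.

\begin{lemma}\label{lem:neg}
There is $Z\in\bigcap_jH^j$ such that $(Z,\phi)=(Z,i\phi')=0$, $(S''(\phi)Z,Z)<0$, and $\|\phi+\tau Z\|_{L^\infty}=(1+\frac\tau2)\Phi(0)+O(\tau^2)$ as $\tau\to0$.
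\end{lemma}

\begin{proof}
We have $\int\Phi^2=4\pi\gamma^{-1/2}$ and $J:=\frac14\int\Phi^4=4\pi\gamma^{-3/2}$. Let $\vartheta$ be real with $\vartheta'\in C_c^\infty$ and $\int\Phi^2\vartheta'=J$. Put $\Psi_\tau(y)=(1+\tau)^{1/2}\Phi((1+\tau)y)$ and
\[v_\tau=\Psi_\tau\exp\Bigl(iy-\frac i4\int_0^y\Psi_\tau^2+i\tau\vartheta\Bigr),\qquad Z=\del_\tau v_\tau|_{\tau=0}.\]
This is a smooth curve through $\phi$ in every $H^j$, and $\|v_\tau\|_{L^\infty}=(1+\tau)^{1/2}\Phi(0)$. This gives the last assertion. The mass $M(v_\tau)$ is constant, and
\[P(v_\tau)=-M(\phi)+(1+\tau)J-\tau\int\Psi_\tau^2\vartheta'\]
has zero derivative at $\tau=0$. Hence $(Z,\phi)=(Z,i\phi')=0$. By \eqref{gauge}, there is a constant $E_1$ such that
\[S(v_\tau)=(1+\tau)^2E_1+(1+\tau)J+\frac{\tau^2}2\int\Psi_\tau^2(\vartheta')^2 .\]
Since $S'(\phi)=0$, we have $2E_1=-J$ and $(S''(\phi)Z,Z)=-J+\int\Phi^2(\vartheta')^2$. The constant $1/\gamma$ satisfies the constraint imposed on $\vartheta'$, so we can let $\vartheta'$ approach it in $L^2(\Phi^2dy)$. Then $(S''(\phi)Z,Z)$ approaches $-J(1-1/\gamma)$, which is negative because $b>0$.
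\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Let $U_\alpha$ be the $\alpha$-neighborhood in $H^1$ of the orbit of $\phi$ under phase and translation. The functions $i\phi$ and $\phi'$ are linearly independent. So for small $\alpha$ there are $C^1$-maps $\theta\colon U_\alpha\to\R/2\pi\mathbb Z$ and $\xi\colon U_\alpha\to\R$ such that $e^{-i\theta}u(\cdot+\xi)$ is close to $\phi$ and orthogonal to $i\phi$ and $\phi'$. Their gradients are linear combinations of $e^{i\theta}i\phi(\cdot-\xi)$ and $e^{i\theta}\phi'(\cdot-\xi)$. Define
\[\mathcal A(u)=\bigl(u,e^{i\theta(u)}iZ(\cdot-\xi(u))\bigr),\qquad Y(u)=-i\mathcal A'(u).\]
The functional $\mathcal A$ is bounded, and invariant under phase and translation. The map $Y\colon U_\alpha\to H^1$ is continuous and equivariant. The orthogonality of $Z$ gives $Y(\phi)=Z$, and the invariance of $\mathcal A$ gives $(Y(u),u)=(Y(u),iu_x)=0$. Along a solution in $U_\alpha$ we therefore have
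\begin{equation}\label{lyap}
\frac d{dt}\mathcal A(u)=-(E'(u),Y(u))=-(S'(u),Y(u)).
\end{equation}

By Lemma \ref{lem:neg} and continuity, we can choose $\tau_0>0$ and then $\alpha$ so small that, for all $u\in U_\alpha$,
\begin{gather*}
S(u+\tau Y(u))\le S(u)+\tau(S'(u),Y(u))\quad\text{for }|\tau|\le\tau_0,\\
\|u-\tau_0Y(u)\|_{L^\infty}<\Phi(0)<\|u+\tau_0Y(u)\|_{L^\infty}.
\end{gather*}
Thus $\|u+\tau Y(u)\|_{L^\infty}=\Phi(0)$ for some $|\tau|\le\tau_0$, and Lemma \ref{lem:var}~(i) gives
\[\tau_0|(S'(u),Y(u))|\ge S(\phi)-S(u).\]
Now take $u_0=\phi+\tau Z$ with $\tau\ne0$ arbitrarily small. Then $S(u_0)<S(\phi)$. If the solution stayed in $U_\alpha$ for all $t\ge0$, the continuous function \eqref{lyap} would be bounded away from zero. Then $\mathcal A(u(t))$ would be unbounded, which is impossible.
\end{proof}

\end{document}
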